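\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\leak}{\operatorname{leak}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Polynomial-time approximation schemes for edge- and
vertex-connectivity network design in bounded-genus graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time approximation scheme (PTAS) for
survivable network design with bounded requirements in edge-weighted graphs
of bounded genus, where each edge can be bought only once. Requirements may
be prescribed for arbitrary pairs, and edges and vertices may have
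capacities, so the scheme covers edge-, element- and vertex-connectivity.
Borradaile, Demaine and Tazari (2009) treated edge-connectivity up to two
and allowed edges to be duplicated. We remove these restrictions, at the
price of a running time whose exponent depends on the accuracy, the genus
and the largest requirement.
\end{abstract}

\section{Introduction}

A network that has to survive failures needs routes that do not fail
together. Two cables in one trench are cut by the same accident, and two
routes through one switch go down with that switch. Most approximation
schemes for network design on surfaces leave both dangers aside: they count
only edge failures, and they let the solution take several copies of an
edge.

We study the problem without these simplifications. In \textsc{Survivable
Network} we are given a multigraph with nonnegative edge lengths, positive
integer capacities on its edges and vertices, and a requirement
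$r(s,t)\in\{0,\dots,k\}$ for each pair of vertices. We seek a shortest
subset of the edges that supports, for each pair separately, an $s$--$t$ flow
of value $r(s,t)$. The flow must respect the capacities of the edges and of
all vertices other than $s$ and $t$. Unit capacities give
\emph{vertex-connectivity}. Raising the capacities of the terminals to $k$
gives \emph{element-connectivity}, and raising those of all vertices gives
\emph{edge-connectivity}. Duplication, where it is wanted, is modelled by
parallel edges.

Borradaile, Demaine and Tazari~\cite{BDT}, extending the planar work
of~\cite{BK}, gave an $O(n\log n)$-time PTAS on surfaces for
edge-connectivity with duplication, when $r(s,t)=\min\{r_s,r_t\}\le2$.
Borradaile and Zheng~\cite{BZ} reached requirement three, again with
duplication, by a method that is confined to the plane. The case $k=1$ is
Steiner forest, which has a PTAS on surfaces~\cite{BHM}. Subset
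TSP~\cite{CFKL} and Steiner tree~\cite{Le} now have schemes even in
minor-free graphs.

The literature without duplication is sparser. In planar graphs there are
PTASes for two-edge-connected spanning subgraphs~\cite{BG} and for
two-edge-connected augmentation~\cite{KMZ}, and a quasi-polynomial scheme for
two-vertex-connected spanning subgraphs~\cite{BCGZ}. Closest to our work,
Neuwohner, Traub and Zenklusen~\cite{NTZ} gave planar PTASes for $k$-edge-
and $k$-vertex-connected spanning subgraphs and for connectivity
augmentation, provided that the ratio between edge lengths is bounded. For
general pairwise requirements, the best published ratios that we know of on
surfaces are those for arbitrary graphs: $2$ for edge- and
element-connectivity~\cite{Jain,FJW}, and $O(k^3\log n)$ for
vertex-connectivity~\cite{CK}.

Our method uses no spanner and no portals. Instead, we look for cuts that an
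optimal solution crosses only a few times and guess the crossing edges. The
cuts are built from a \emph{fractional guess} of the optimum, in such a way
that the loss caused by a wrong guess is bounded by a linear function. The
ellipsoid method then finds a good guess, in the round-or-cut manner
of~\cite{CFLP}. Between these cuts, linear programming duality supplies
further cuts that reveal a constant fraction of the remaining length, so a
constant number of rounds reveals almost all of it.

We borrow several tools. Shifting is due to Baker~\cite{Baker}, and its
version with overlapping layers for higher connectivity appears
in~\cite{NTZ}. We also use tree-cotree decompositions~\cite{Eppstein},
low-diameter partitions~\cite{KPR,AGGNT}, and the terminal sampling
of~\cite{CK}. Our second layering is akin to that of Dvo\v r\'ak and
Sereni~\cite{DS} for graphs of bounded treewidth. The result is the
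following.

\begin{theorem}\label{thm:main}
For all fixed $g\ge0$, $k\ge1$ and $\eps>0$ there is a deterministic
polynomial-time $(1+\eps)$-approximation algorithm for \textsc{Survivable
Network}, with arbitrary edge lengths, edge and vertex capacities, and
requirements at most $k$, in graphs of Euler genus at most $g$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

Constants and exponents may depend on $g$, $k$ and $\eps\le1$. Put
$\kappa=2(g+1)k$. For a vertex set $X$, let $\delta(X)$ be the set of edges
leaving $X$ and $E(X)$ the set of edges inside $X$. We identify edge sets
with their incidence vectors and write $\ell(x)=\sum_e\ell_ex_e$.

Embeddings are cellular, on orientable or nonorientable surfaces~\cite{MT};
for fixed $g$ one can be found in linear time~\cite{Mohar}. We identify the
edges of a connected embedded graph $G=(V,E)$ with those of its dual $G^*$,
and we add edge sets modulo two. The cuts of $G$ form a subspace of
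codimension at most $g$ in the space of even subgraphs of $G^*$. The same
holds with $G$ and $G^*$ exchanged.

An \emph{instance} is a connected embedded graph $G$ of Euler genus at most
$g$ and maximum degree three, with \emph{elements} of three kinds, each
having a capacity $c_e\in\{1,\dots,k\}$:
\begin{itemize}
\item \emph{rings}, which are pairwise disjoint facial cycles or single
vertices;
\item \emph{rigid sets}, which are connected subgraphs of capacity $k$;
\item \emph{links}, which are edges in no ring or rigid set, and have
lengths.
\end{itemize}
The number of links is $m$. Rings and rigid sets are \emph{free}. They cost
nothing, and every set of links that we use as a solution is understood to
include them and their edges. Edges in no element cannot be used. Vectors on
the links are zero on all other edges.

Requirements are given for pairs of rings, called \emph{demands}. A set
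$X\subseteq V$ \emph{splits} an element if it contains some but not all of
its vertices. It \emph{separates} a demand if it contains one of the two
rings and misses the other. Let $f(X)$ be the largest requirement separated
by $X$, or $0$ if there is none. For $y\in[0,1]^m$, the \emph{value}
$\val_y(X)$ is the sum of $c_ey_e$ over the elements split by $X$, with
$y_e=1$ for free elements. The \emph{violation} of $X$ is
$\max\{0,f(X)-\val_y(X)\}$. We say that $y$ \emph{covers} $\Omega\subseteq V$
if no subset of $\Omega$ is violated, and that $y$ is \emph{feasible} if it
covers $V$. By parity:
\begin{equation}\label{eq:parity}
\parbox{0.85\linewidth}{If $X_1\sd\cdots\sd X_j$ separates a demand and no
$X_i$ splits either of its rings, then some $X_i$ separates it.}
\end{equation}

To turn the input into an instance, treat components separately, delete
loops, and truncate capacities at $k$. As in~\cite{KN}, replace each vertex
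of degree $d$ by a facial cycle of length $\max\{d,3\}$, which becomes a ring
with the capacity of that vertex. The original edges become the links. By the
max-flow min-cut theorem, the feasible solutions are unchanged.

\begin{lemma}\label{lem:short}
Fix a demand $\{s,t\}$.
\begin{enumerate}[(i)]
\item There is a linear map $\psi$ from the even subgraphs of $G^*$ to
$\mathbb Z_2^g\times\mathbb Z_2$ such that an even subgraph with no edge of
$s$ or $t$ is the cut of a set separating $\{s,t\}$ if and only if its image
is $(0,1)$.
\item If $X$ separates $\{s,t\}$ and $\val_F(X)<k$ for a set $F$ of links,
then some $X'$ separates $\{s,t\}$ and has $\delta(X')\subseteq\delta(X)$ and
$|\delta(X')\cap F|<\kappa$, free edges included.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ record the class modulo cuts and the parity of the intersection
with a fixed $s$--$t$ path. For (ii), decompose $\delta(X)$ into dual cycles
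and keep at most $g+1$ of them with the same total image. Each uses at most
two edges of any ring, since a ring bounds a face. Finally, $X$ splits no
rigid set and fewer than $k$ elements of $F$.
\end{proof}

The next lemma is known in randomized form~\cite{AGGNT}. We derandomize the
construction and potential function of that paper, with no care for the
constant.

\begin{lemma}\label{lem:ldd}
There is $\beta=\beta(g)\ge1$ with the following property. Given a graph of
Euler genus at most $g$, edge vectors $x,\ell\ge0$ and $d>0$, we can partition
the vertices in polynomial time into parts that induce connected subgraphs of
$x$-diameter at most $d$. The edges between different parts have $x_e>0$ and
total $\ell$-length at most $\beta\ell(x)/d$.
\end{lemma}

\begin{proof}
The graph has no $K_h$ minor for $h=g+7$. Measure distances by $x$, scaled so
that $d=6$. Put $a=6h$ and delete the edges with $x_e>1/a$, which costs at
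most $a\ell(x)$.

We first form \emph{supernodes}. Take a component $C$ of the unassigned
vertices. Let $T$ consist of one vertex of $C$ and of shortest paths in $C$
from it to one neighbour of each adjacent supernode. With
$D(u)=\dist_C(u,T)$, the new supernode is $\{u\in C:D(u)\le R\}$ for some
$R\in[0,1]$. By induction, the supernodes adjacent to a component are
pairwise adjacent, so there are fewer than $h$ of them.

For unassigned $u$, let $D_S(u)$ be its distance to the supernode $S$ through
unassigned vertices, and put $\Phi(u)=\sum_S\exp(-aD_S(u))\le h$. For
assigned $u$, put $\Phi(u)=h+\exp(a)$. If $u\in C$ stays unassigned, the new
supernode is within distance $D(u)-R+1/a$ of it, and $D_S(u)$ changes only if
$R\ge D(u)-D_S(u)$. So for every $u\in C$, $\Phi(u)$ grows by at least
\[
\exp(-1-aD(u)+aR)-\sum_S\exp(-aD_S(u))\cdot\mathbf 1[R\ge D(u)-D_S(u)].
\]
Suppose $R$ has density $ca\exp(-aR)$, where $c$ is the normalizing factor.
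Then the expected growth is at least
$c(a/\exp(1)-h)\exp(-aD(u))\ge ch\exp(-aD(u))$. An edge $e=uv$ of $C$ with
$D(u)\le D(v)$ is cut with probability at most $cax_e\exp(-aD(u))$. Hence for
some $R$ the length cut is at most six times the growth of
$\sum_{e=uv}\ell_ex_e(\Phi(u)+\Phi(v))$. We find such an $R$, up to an
additive error $\ell(x)/n$, by trying the at most $n$ distinct balls, where
$n$ is the number of vertices. The total is $O_h(\ell(x))$ by telescoping.

We now split each supernode. Choose centres greedily, at least $1$ apart, on
each path of $T$. Every vertex is within distance $2$ of the set $N$ of
centres and within distance $3$ of at most $7h$ centres. Take a remaining
centre $z$ and put $\varphi(u)=\dist(u,z)-\dist(u,N)$, where distances and
$N$ refer to what remains of the supernode. Remove the part
$\{\varphi\le\theta\}$ for the cheapest $\theta\in[0,1]$. The function
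$\varphi$ does not increase along shortest paths to $z$, so this part has
radius at most $3$. It does not decrease along shortest paths to $N$, so the
other vertices stay within distance $2$ of a remaining centre. A uniform
$\theta$ cuts $e$ with probability at most $2x_e$, and only if $e$ has an end
within distance $3$ of $z$. These cuts therefore cost at most $28h\ell(x)$.
\end{proof}

\begin{lemma}[Rounding]\label{lem:round}
There is $\rho=\rho(g,k)\ge1$ such that every feasible $y$ can be turned in
polynomial time into a feasible set of links of length at most
$\sum_e\ell_e\min\{1,\rho y_e\}$.
\end{lemma}

\begin{proof}
Put $d=1/(5k\kappa)$ and $\rho=\beta/d$. Buy the links with $y_e\ge1/\rho$,
and delete them and the free edges from $G^*$. Apply Lemma~\ref{lem:ldd} with
$x=y$, and buy the edges between different parts. The resulting set $Y$ has
the stated length. Fix a shortest-path tree in each part.

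Suppose that $X$ separates $\{s,t\}$ and $\val_Y(X)\le r(s,t)-1$. By
Lemma~\ref{lem:short} we may assume $|\delta(X)\cap Y|<\kappa$. The dual graph
$\delta(X)\sm Y$ has fewer than $2\kappa$ odd vertices, an even number in each
part. So $\delta(X)$ is the sum of $\delta(X)\cap Y$, fewer than $\kappa$ tree
paths, and fundamental cycles within parts. Keep at most $g+1$ of these cycles
with the same total image under $\psi$. This gives a set $X'$ that separates
$\{s,t\}$ and has $\delta(X')\cap Y=\delta(X)\cap Y$. Moreover
$y(\delta(X')\sm Y)\le2d\kappa+3d(g+1)<1/k$. Thus $\val_y(X')<r(s,t)$, a
contradiction.
\end{proof}

Rounding an optimal fractional solution gives a feasible set $H$ with
$\ell(H)\le\rho\OPT$.

\section{Scaffolds and the Structure Theorem}\label{sec:structure}

The object below takes the place of the mortar graph of~\cite{BDT}. Let
$\mathcal S$ be a laminar family of vertex sets containing $V$. For
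$S\in\mathcal S$, let $S^\circ$ be the union of the children of $S$, and call
$Z(S)=S\sm S^\circ$ its \emph{zone}. For $S\ne V$, the components of
$G[S^\circ]$ are the \emph{pockets} of $S$. The set of edges from such a
pocket $W$ to $V\sm S$ is denoted by $\leak(W)$.

\begin{definition}[Scaffold]\label{def:scaffold}
Let $K$ be a set of links, together with the free elements, and let
$x\in[0,1]^m$. The family $\mathcal S$ is an \emph{$(\eta,L)$-scaffold} for
$K$ and $x$ if the following hold.
\begin{enumerate}[(S1)]
\item For $S\ne V$, the graphs $G[S]$, $G-S^\circ$ and $K[Z(S)]$ are nonempty
and connected, and every edge of $K\cap\delta(S)$ has an end in $Z(S)$.
\item Every pocket $W$ has $x(\leak(W))\le\eta$.
\item Every $S$ comes with a chain of sets from $\varnothing$ to $S$ in which
each step adds a child of $S$ or one vertex of $Z(S)$. Each member $C$ of the
chain splits at most $L$ elements of $K$ and has $x(\delta(C))\le L$.
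\end{enumerate}
\end{definition}

\begin{theorem}[Structure Theorem]\label{thm:structure}
For $0<\eta\le1$ there are constants $\alpha$ and $L$ with the following
property. Given the input instance, a feasible set $H$, and $x\in[0,1]^m$ with
$\ell(x)\le2\ell(H)$, we can find in polynomial time sets $K\supseteq H$ and
$B$ of links, and instances $G_0,G_1,\dots$ on the same graph, called
\emph{windows}, whose links are links of $G$, such that:
\begin{enumerate}[(i)]
\item $\ell(K)\le\alpha\ell(H)$ and $\ell(B)\le2\eps\ell(H)$. Every link lies
in at most two windows, and the set $O$ of links in two windows has
$\sum_{e\in O}\ell_ex_e\le\eps\ell(H)$.
\item A feasible set of $G$ restricts to a feasible set of each window. If
$Y_i$ is feasible for $G_i$ for all $i$, then $B\cup\bigcup_iY_i$ is feasible
for $G$.
\item Each window comes with an $(\eta,L)$-scaffold for the restrictions of
$K$ and $x$.
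\end{enumerate}
\end{theorem}

The vector $x$ is our guess of the optimum. We first group the faces into
cells of small $x$-diameter, then layer the cells, and finally read the
scaffolds off the complement of a dual forest.

\subsection{Constructing a dual forest}

Apply Lemma~\ref{lem:ldd} to $G^*-H$ with $d=\eta/2$, and call the parts
\emph{cells}. Let $K$ consist of $H$ and the edges between different cells.
Then $\ell(K)\le\alpha\ell(H)$ for $\alpha=1+4\beta/\eta$. Fix a shortest-path
tree in each cell. Its paths avoid $K$ and have $x$-length at most $\eta$.

Let $D$ be the graph whose vertices are the cells and whose edges are those of
$K$, with distances counted in edges. Apply Lemma~\ref{lem:ldd} to $D$ with
$d=\lceil\alpha\beta/\eps\rceil$. The set $B_0$ of edges between its parts has
length at most $\eps\ell(H)$. Put $R=\kappa(d+1)$. A dual cycle with fewer
than $\kappa$ edges of $B_0$ meets at most $\kappa$ parts, so it stays within
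distance $R$ of each of its cells.

Call a cycle of $G^*$ \emph{essential} if it is not a cut of $G$. Choose a
maximal family of disjoint balls of radius $R$ in $D$, each containing an
essential cycle of $G^*$; this property can be tested by linear algebra. The
centres of the balls are the \emph{roots}. If there is no such ball, take one
arbitrary root. The \emph{depth} of a cell, and of each face in it, is its
distance in $D$ from the roots. By maximality,
\begin{equation}\label{eq:essential}
\parbox{0.85\linewidth}{an essential cycle with fewer than $\kappa$ edges of
$B_0$ stays at depth at most $3R$.}
\end{equation}

Let $\tau$ be the union of the cell trees and a breadth-first forest of $D$
grown from the roots. It is a spanning forest of $G^*$ with one tree per root.
It contains no nonempty cut of $G$, so $\Gamma=G-\tau$ is connected. Delete
vertices of degree one from $\Gamma$, one at a time, for as long as possible,
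and call what remains the \emph{core}. The components of $\Gamma$ minus the
core are the \emph{pendant trees}.

\begin{lemma}\label{lem:core}
There is a chain from $\varnothing$ to $V$, each step of which adds a core
vertex or a pendant tree, such that at most $16g+3$ edges of $\Gamma$ leave
any member.
\end{lemma}

\begin{proof}
Consider a connected graph of cycle rank $\mu$ with at most $\lambda$ vertices
of degree one. A spanning tree has at most $2\mu+\lambda$ leaves. So at most
$3\mu+\lambda$ edges leave any prefix of a search order of that tree. We use
this observation to order the core so that at most $16g$ core edges leave any
prefix. Adding each pendant tree right after its core neighbour then proves
the lemma.

With one root, $\Gamma$ has cycle rank at most $g$ and we are done. Otherwise,
$\tau$ induces a spanning tree on each chosen ball. So each tree $\tau_j$ of
$\tau$ has an edge $n_j\notin\tau$, with both dual ends in $\tau_j$, whose
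fundamental cycle is essential. Let $\Gamma_1,\Gamma_2,\dots$ be the
components of $\Gamma$ minus all $n_j$, and let $Q$ arise from $\Gamma$ by
contracting them.

A set of edges $n_j$ is a cut of $Q$ exactly when the sum of their fundamental
cycles is a cut of $G$, because even subgraphs that agree outside $\tau$ are
equal. Hence $Q$ is bridgeless and has cycle rank at most $g$. It follows that
its degrees are at most $2g$ and that it has an order with at most $3g$ edges
leaving any prefix.

The tree $\tau_j$ merges its faces into one face of $\Gamma$, whose boundary
walk contains $n_j$ and no other $n_i$. If this walk meets $\Gamma_a$, then
$n_j$ has an end in $\Gamma_a$. So at most $2g$ trees of $\tau$ touch
$\Gamma_a$. An even subgraph of $\Gamma_a$ that is a cut of $G^*$ is
determined by the sides on which these trees lie. Therefore $\Gamma_a$ has
cycle rank at most $3g$. Its part of the core is connected and has at most
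$2g$ vertices of degree one, so it has an order with at most $11g$ edges
leaving any prefix. Concatenating these orders along the order of $Q$ gives
the bound $3g+2g+11g$.
\end{proof}

\subsection{Cutting the graph into windows}

Let $w=\lceil(\kappa+1)(\alpha+2)/\eps\rceil$. Take an integer $b_1$ with
$3R<b_1\le3R+w$, and put $b_i=b_1+(i-1)w$ for $i\ge1$ and $b_0=0$. Let
$I_i=[b_i,b_{i+1}+\kappa]$, and let $E_i$ be the set of edges both of whose
dual ends have depth in $I_i$. An edge lies in at most two sets $E_i$, and it
lies in two for at most $\kappa+1$ choices of $b_1$. Let $B_1$ be the set of
edges of $K$ that lie in two. By averaging, we can choose $b_1$ so that
$\ell(B_1)+\sum_{e\in O}\ell_ex_e\le\eps\ell(H)$. With $B=B_0\cup B_1$, this
gives (i).

The links of the window $G_i$ are the links in $E_i$. An edge of $\tau$ is
\emph{void} if neither of its dual ends has depth in $I_i$; it belongs to no
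element of $G_i$. Every other edge outside $E_i$ becomes a rigid set. A ring
with an edge in $E_i$ is kept. Its face has depth in $I_i$, so none of its
edges is void. Every other ring is replaced by one of its vertices.

Consider a cut with no rigid edge. At a face whose depth is outside $I_i$, it
has only void edges. Its void edges thus form an even subgraph of $\tau$, so
there are none. Hence feasibility for $G_i$ means exactly that no $X$ with
$\delta(X)\subseteq E_i$ is violated in $G$. This gives the first half of
(ii).

For the second half, let $Y=B\cup\bigcup_iY_i$, and suppose that $X$ separates
$\{s,t\}$ with $\val_Y(X)<r(s,t)$. By Lemma~\ref{lem:short} we may assume
$|\delta(X)\cap B|<\kappa$. Decompose $\delta(X)$ into dual cycles. None of
them visits both depths $b_i$ and $b_i+\kappa$ for an $i\ge1$, so each lies
in some $E_i$. Each inessential cycle is a cut. The union of the essential
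cycles is then also a cut, and it lies in $E_0$ by~\eqref{eq:essential}. So
$\delta(X)$ is a disjoint union of cuts, each inside one $E_i$.
By~\eqref{eq:parity}, one of them separates $\{s,t\}$. It is violated, a
contradiction.

\subsection{Constructing the scaffolds}

It remains to prove (iii). Fix a window, restrict $x$ to it, and let $K_i$
consist of $K\cap E_i$ and the rigid edges. A path of $\tau$ visits at most
two cells of each depth. This gives the first of the following facts, and the
other two are immediate from the construction.
\begin{enumerate}[(a)]
\item A path of $\tau$ has at most $L_0$ edges of $K_i$ and $x$-length at most
$L_0$, for a constant $L_0$.
\item A path of $\tau$ that avoids $K_i$ is void or lies in one cell, so its
$x$-length is at most $\eta$.
\item An edge of $\Gamma\sm K_i$ lies in a cell of depth in $I_i$, so its
fundamental cycle avoids $K_i$.
\end{enumerate}

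The zone of $V$ is the core, and the children of $V$ are the pendant trees,
rooted towards the core. Every other set $S$ of the scaffold will also consist
of a vertex $v$ and all its descendants in a pendant tree. The parent edge of
$v$ is the only edge of $\delta(S)$ outside $\tau$. So $\delta(S)$ is the
fundamental cycle of that edge, and $P=\delta(S)\cap\tau$ is a dual path. Let
$Z(S)$ be the smallest subtree containing $v$ and the inner ends of the edges
of $K_i\cap\delta(S)$. The children of $S$ are the subtrees hanging from
$Z(S)$.

\emph{Property (S1).} Below each tree edge of $Z(S)$ lies an end of an edge of
$K_i\cap\delta(S)$. That edge is on the fundamental cycle of the tree edge,
which therefore belongs to $K_i$ by (c). The other assertions are clear.

\emph{Property (S2).} Let $W$ be a pocket of $S$. Then $\leak(W)\subseteq P$.
By (b), it suffices to show that for each edge $a\in P\cap K_i$, all of
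$\leak(W)$ lies on one side of $a$ in $P$.

Let $U$ be the set of faces on one side of $a$ in its tree of $\tau$. The dual
edges leaving $U$ form an even subgraph $J$ of $G$ with $J\cap\tau=\{a\}$. If
$J$ met $S^\circ$, then a lowest vertex of $S^\circ$ met by $J$ would have only
its parent edge in $J$, which is impossible. So the faces around any vertex of
$W$ are all in $U$ or all outside $U$. Since $W$ is connected, the same
alternative holds throughout $W$, as required.

\emph{Property (S3).} For $V$, use Lemma~\ref{lem:core}. For $S\ne V$, the
tree $Z(S)$ has at most $L_0+2$ leaves by (a). Take a search order of it, and
add each child right after its neighbour in the zone. In both cases, each
member $C$ has a bounded number $j$ of edges of $\Gamma$ in $\delta(C)$. The
forest $\delta(C)\cap\tau$ has at most $2j$ odd vertices, so it is a union of
at most $j$ paths. Now apply (a), noting that an edge belongs to at most two
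elements. This proves Theorem~\ref{thm:structure}. \qed

\section{Obtaining a PTAS for bounded-genus graphs}\label{sec:ptas}

The following subroutine is proved in Section~\ref{sec:sweep}. Its algorithm
does not know $F$.

\begin{theorem}[Sweep Theorem]\label{thm:sweep}
Fix $t$ and $\eps$. Given an instance, a feasible set $H$ and a chain
$\mathcal C$ of vertex sets, we can find in polynomial time a feasible set $Y$
such that, for every feasible set $F$,
\[
\ell(Y)\le\ell(F)+\ell(U)+\eps\ell(H).
\]
Here a member of $\mathcal C$ is \emph{good} if it splits at most $t$ elements
of $F\cup H$, and $U$ is the set of links of $H$ split by no good member.
\end{theorem}

We apply it to a scaffold from the leaves upwards, a bounded number of levels
at a time. We first show how to pass from one solution to another.

\subsection{Switching solutions inside pockets}

Fix a window and its scaffold. A pocket $W$ of $S$ is \emph{clean} for $F$ if
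$F\cap\leak(W)=\varnothing$. It is \emph{served} by $Y$ if
$K[Z(S)]\subseteq Y$ and $Y\cap E(S)$ covers $W$. By (S1), every pocket is
clean for $K$. Pockets form a laminar family, since each child of $S$ lies in
one pocket of $S$.

\begin{lemma}\label{lem:switch}
Let $\Omega$ be $V$, a set $S^\circ$ with $S\ne V$, or a pocket, and let $F$
cover $\Omega$. Let $\mathcal W$ be a family of pockets inside $\Omega$ that
are clean for $F$ and served by $Y$. Obtain $F^-$ from $F$ by deleting links
that have an end in at least $\kappa$ members of $\mathcal W$. Then
$F^-\cup Y$ covers $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $X\subseteq\Omega$ separates $\{s,t\}$ and
$\val_{F^-\cup Y}(X)<r(s,t)$. By Lemma~\ref{lem:short} we may assume
$|\delta(X)\cap Y|<\kappa$. We can keep $X\subseteq\Omega$, by complementing
if necessary, because $G-\Omega$ is connected or empty. Call a member of
$\mathcal W$ \emph{tame} if $X$ does not split the zone of its set. Zones are
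disjoint and connected in $Y$, so every deleted link has an end in a tame
pocket.

For a maximal tame pocket $W$ of a set $S$, let $X_W$ be the set of vertices
of $W$ on the side of $X$ opposite to $Z(S)$. Then
$\delta(X_W)\cap E(S)\subseteq\delta(X)$. So $X_W$ splits neither $s$ nor $t$,
and since $W$ is served, it does not separate them. By~\eqref{eq:parity},
$X'=X\sd\bigcup_WX_W$ separates $\{s,t\}$.

By maximality, $Z(S)$ meets no tame pocket. Thus $X'$ does not split
$W\cup Z(S)$, which contains both ends of every edge of $F$ at $W$. It follows
that $\delta(X')\cap F\subseteq\delta(X)\cap F^-$. So $X'\subseteq\Omega$ is
violated by $F$, a contradiction.
\end{proof}

\subsection{Solving a window}

Let $H\subseteq K$ be feasible for the window, let $\eta=\eps/(2\kappa)$, and
let $\Delta>2\kappa$ be an integer constant. Number the levels of the scaffold
from $0$, starting at $V$. Given an offset $o\in\{1,\dots,\Delta\}$, the
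\emph{heads} are $V$ and the sets at levels $o,o+\Delta,o+2\Delta,\dots$.

For a head $S\ne V$ and $1\le j\le2\kappa$, \emph{tier} $j$ of $S$ consists of
its descendants $j-1$ levels down. The sets in the first $\kappa$ tiers are
the \emph{gates} of $S$. Let $A$ be the set of links of $K$ with an end in the
zone of a set in some tier. Choose $o$ so that
$\ell(A)\le4\kappa\ell(K)/\Delta$.

Let $H_S$ be the set of links of $H\sm A$ for which $S$ is the smallest head
containing both ends. By (S1), a link $e\in H_S$ leaves no set of any tier. So
neither end lies in a lower head. If $S\ne V$, then $e$ lies inside nested
pockets $W_1(e)\supset\dots\supset W_{2\kappa}(e)$, one from each tier of $S$.

Refine the chain (S3) of a head $S$ by inserting the chains of its
descendants, stopping at lower heads. Each member of the resulting chain
$\mathcal C_S$ is a disjoint union of at most $\Delta$ members of the original
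chains. So it satisfies the bounds of (S3) with $\Delta L$ in place of $L$.
Each $e\in H_S$ is split by some member $C_e$.

\begin{center}\fbox{\begin{minipage}{0.94\linewidth}
\textbf{Algorithm \textsc{Climb}.}\\
\textit{Input.} A window, its scaffold, and $H$.\\
\textit{Output.} A feasible set $Y_V$ of the window.\\[1ex]
For each head $S$, from the bottom up:
\begin{enumerate}
\item Let $A_S$ be the union of $A$ and all $Y_T$ for heads $T\subsetneq S$.
\item Form an instance $J_S$ from the window by giving $A_S$ length zero. If
$S\ne V$, also make $G-S^\circ$ a rigid set, and discard the links outside $K$
that leave a gate of $S$.
\item Obtain $Y_S$ from Theorem~\ref{thm:sweep}, applied to $J_S$, the
solution $A_S\cup H_S$ and the chain $\mathcal C_S$. Use $t=t_0+\Delta L+1$,
where $t_0=\lceil\Delta L/\eps\rceil$.
\end{enumerate}
\end{minipage}}\end{center}

\begin{lemma}\label{lem:climb}
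Define the linear function
\[
P(z)=\sum_S\sum_{e\in H_S}\ell_e\Bigl(\frac{z(\delta(C_e))}{t_0}
+\sum_{j=1}^{2\kappa}z\bigl(\leak(W_j(e))\bigr)\Bigr),
\]
omitting the last sum when $S=V$. Then $P(x)\le2\eps\ell(H)$, and for every
feasible set $F$ of the window,
\[
\ell(Y_V)\le\ell(F)+P(F)+\eps\ell(H)+4\kappa\ell(K)/\Delta.
\]
\end{lemma}

\begin{proof}
The bound on $P(x)$ follows from (S2), (S3) and the choice of $\eta$ and
$t_0$.

Put $\Omega_V=V$, and $\Omega_S=S^\circ$ for the other heads. A set of links
of $J_S$ is feasible if and only if it covers $\Omega_S$, and we ignore links
with no end in $\Omega_S$. No link of $J_T$ is in the leak of a pocket of a
gate of $T$. So $A_S$ serves all pockets of the gates of heads $T\subsetneq S$.
Every link of $H$ that has an end in $\Omega_S$ and is not in $A\cup H_S$ lies
in $\kappa$ such pockets. By Lemma~\ref{lem:switch}, $A_S\cup H_S$ covers
$\Omega_S$. None of its links was discarded, because $Y_T\subseteq E(T)$. So
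step~3 is legitimate.

We now divide $F$ among the heads. Call a pocket in a tier of $S$
\emph{sealed} if it and the pockets containing it in the earlier tiers of $S$
are all clean for $F$. Let $F_S^+$ be the set of links of $F$ with an end in a
sealed pocket of tier $\kappa+1$ of $S$, and let $F_V^+=F$. Put
\[
F_S=F_S^+\sm\bigcup_{T\subsetneq S}F_T^+ .
\]
For $S\ne V$, each link of $F_S^+$ lies inside a set of tier $\kappa+1$. So
the sets $F_S$ are disjoint, and $F_S$ consists of links of $J_S$. Let $H_S'$
be the set of $e\in H_S$ for which $W_{2\kappa}(e)$ is not sealed, with
$H_V'=\varnothing$. We claim that $A_S\cup F_S\cup H_S'$ covers $\Omega_S$.

A link of $F_T^+$ with $T\subsetneq S$ has an end in $\kappa$ clean gate
pockets of $T$, and these are served by $A_S$. For $S=V$, the claim is
therefore Lemma~\ref{lem:switch}.

For $S\ne V$, let $W$ be a sealed pocket of a set $S'$ in one of the tiers
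$\kappa+1,\dots,2\kappa$ of $S$. The links of $F$ at $W$ lie in
$F_S^+\cap E(S')$. Apply Lemma~\ref{lem:switch} with $\Omega=W$ and
$Y=A_S\cap E(S')$, using the gate pockets of the heads inside $W$. It shows
that $A_S\cup F_S$ serves $W$. Now apply the lemma to $H$, with
$\Omega=\Omega_S$ and $Y=A_S\cup F_S$. It lets us delete the links of lower
heads, as before. It also lets us delete $H_S\sm H_S'$, each link of which
lies in $\kappa$ pockets $W$ of this kind. This proves the claim.

Use this solution as the comparison in Theorem~\ref{thm:sweep}. A member of
$\mathcal C_S$ splits no lower head, and hence no link of any $Y_T$. So it is
good unless it splits more than $t_0$ links of $F$. We obtain
\[
\ell(Y_S\sm A_S)\le\ell(F_S)+\ell(H_S')
+\sum_{e\in H_S}\ell_e\frac{|F\cap\delta(C_e)|}{t_0}+\eps\ell(H_S).
\]
For each $e\in H_S'$, some $\leak(W_j(e))$ meets $F$. Summing over the heads
and adding $\ell(A)$ proves the lemma.
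\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Compute a feasible set $H$ with $\ell(H)\le\rho\OPT$. We may assume
$\ell(H)>0$. Let $F$ be an optimal solution.

Given a guess $x\in[0,1]^m$ with $\ell(x)\le2\ell(H)$, apply
Theorem~\ref{thm:structure} and run \textsc{Climb} in each window with
$\Delta=\lceil4\kappa\alpha/\eps\rceil$. Let $Y_x$ be the union of $B$ and the
results; it is feasible. Let $P_x(z)$ be the sum of $\sum_{e\in O}\ell_ez_e$
and the functions $P$ of all windows. Its coefficients are nonnegative and
known. Since each link is in at most two windows,
\begin{equation}\label{eq:guess}
P_x(x)\le5\eps\ell(H)\qquad\text{and}\qquad
\ell(Y_x)\le\ell(F)+P_x(F)+6\eps\ell(H).
\end{equation}

Run the central-cut ellipsoid method~\cite{GLS}, starting from a ball
containing $[0,1]^m$. If the centre $x$ is outside the cube or has
$\ell(x)>2\ell(H)$, cut with the violated inequality. Otherwise record $Y_x$
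and keep the half-space $P_x(z)\ge P_x(x)$, stopping if $P_x=0$.

Put $\theta=\min\{1/6,\ell(H)/\sum_e\ell_e\}$, and consider the box of points
$z\in[0,1]^m$ within $\theta$ of $F$ in every coordinate. These points satisfy
$\ell(z)\le2\ell(H)$ and $P_x(z)\ge\frac56P_x(F)$. As long as every guess has
$P_x(F)>6\eps\ell(H)$, the box is never cut. Its volume is $\theta^m$, so this
can last only for a known polynomial number of steps. By~\eqref{eq:guess}, the
shortest solution recorded by then has length at most $(1+12\rho\eps)\OPT$.
Since $\rho$ does not depend on $\eps$, rescaling $\eps$ gives the ratio.

\paragraph{Running time.}
There are polynomially many guesses, windows and heads. Each head needs one
call to Theorem~\ref{thm:sweep}, with $t$ depending only on $g$, $k$ and
$\eps$. This proves Theorem~\ref{thm:main}. \qed

\section{The Sweep Theorem}\label{sec:sweep}

Since we may return $H$, assume $\ell(F)\le\ell(H)$ and discard all links
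longer than $\ell(H)$. Put $q=\lceil\rho/\eps\rceil$. A vector $y\in[0,1]^m$ is
\emph{admissible} if its entries are multiples of $1/(qm)$ and $y\ge H/q$. The
lower bound costs little, and it ensures that a violated set splits fewer than
$kq$ elements of $H$. Rounding an entry up to a multiple of $1/(qm)$ increases
$\rho\ell(y)$ by at most $\eps\ell(H)/m$.

\subsection{Summarizing a region}

Fix a constant $p$. A \emph{boundary} for $X\subseteq V$ is a set $\Pi$ of at
most $p$ elements split by $X$, including all those of $H$, with admissible
values on its links. The other links leaving $X$ get value zero.

The \emph{interface} of $S\subseteq X$ records, for each $e\in\Pi$, whether $S$
contains all, none or only part of $e\cap X$. The \emph{sketch} of $S$ consists
of its interface, the elements of $H$ inside $X$ that it splits, and, for each
link among these, the end that lies in $S$. We consider only sketches with
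fewer than $kq$ such elements. The \emph{inner value} of $S$ is the
contribution to $\val_y(S)$ of the elements inside $X$.

\begin{lemma}\label{lem:summary}
\begin{enumerate}[(i)]
\item We can list one set for each sketch in polynomial time.
\item Let $S_1,S_2\subseteq X$ have the same sketch, and let
$T\subseteq V\sm X$. Then $S_1\cup T$ and $S_2\cup T$ split the same elements
of $H\cup\Pi$. If the free ones among these have total capacity $a$, the two
sets separate the same demands of requirement greater than $a$.
\item Fix admissible values inside $X$. There is a list of at most
$3^pk^2(k+1)$ subsets of $X$, of inner value less than $k$, with the following
property. For all values inside $V\sm X$ and all $T\subseteq V\sm X$, the
largest violation of a set $S\cup T$ with $S\subseteq X$ is zero or is
attained with $S$ in the list.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There are polynomially many candidate sketches. For each, form a
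hypergraph on $X$ from the unsplit elements of $H$ inside $X$ and the sets
$e\cap X$ marked ``all'' or ``none''. A set with this sketch is a union of
components. It keeps its sketch if we retain just one of its components for
each element of the sketch that it meets. So it suffices to try unions of at
most $p+kq$ components.

(ii) The first assertion is clear. The set $S_1\sd S_2$ splits no element of
$H$ other than the free ones in question. Since $H$ is feasible, it separates
no demand of requirement greater than $a$. Apply~\eqref{eq:parity}.

(iii) Fix an interface and $j\in\{1,\dots,k\}$. Scan the sets $S$ with this
interface and inner value less than $k$, in order of inner value. Keep $S$ if
there is a $T$ such that $S\cup T$ splits fewer than $k$ rings and
$f(S\cup T)\ge j$, whereas $f(S'\cup T)<j$ for all $S'$ kept before. The kept
sets, over all interfaces and all $j$, have the stated property. It remains to
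show that one scan keeps at most $k(k+1)$ sets.

Let $S_1,S_2,\dots$ be kept, with witnesses $T_1,T_2,\dots$. Let $d_i$ be a
demand of requirement at least $j$ separated by $S_i\cup T_i$. Let $Z_i$ be
the set of rings inside $X$ split by $S_i$, and $Z_i'$ the set of the other
rings split by $S_i\cup T_i$. Both sets miss $d_i$. As the interface is fixed,
$S_h\cup T_i$ splits exactly the rings $Z_h\cup Z_i'$.

Say that $i$ is of the first kind if $d_i$ meets $Z_h$ for all $h<i$. If $i$ is
of the second kind, take $h<i$ with $d_i\cap Z_h=\varnothing$. Then
$S_h\sd S_i$ separates $d_i$. For $l>i$, neither $S_h\cup T_l$ nor
$S_i\cup T_l$ separates $d_i$, so $d_i$ meets $Z_l'$ by~\eqref{eq:parity}.

The skew two-families theorem~\cite{Frankl} says that a sequence of pairs
$(A_i,B_i)$ with $|A_i|\le a$, $|B_i|\le b$, $A_i\cap B_i=\varnothing$ and
$A_h\cap B_i\ne\varnothing$ for $h<i$ has length at most $\binom{a+b}{a}$.
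Apply it to the pairs $(Z_i,d_i)$ of the first kind and to the pairs
$(d_i,Z_i')$ of the second. Each kind occurs at most $\binom{k+1}{2}$ times.
\end{proof}

The sketches and inner values of such a list form a \emph{summary} of $X$. By
(ii), the summary determines the largest violations in (iii). There are only
polynomially many possible summaries.

\subsection{Dynamic programming over regions}

A \emph{plan of width $p$} is a feasible admissible vector $y$ together with a
binary tree of vertex sets. The root is $V$, and each non-leaf is the disjoint
union of its children. Each set splits at most $p$ elements of positive value,
and each link of $H$ inside a leaf has value one. A link is \emph{hidden} if it
is inside a leaf and not in $H$. The \emph{price} of the plan is
\[
\rho\sum_{e\text{ hidden}}\ell_ey_e
+\sum_{e\text{ not hidden}}\ell_e\min\{1,\rho y_e\}.
\]

\begin{lemma}\label{lem:dp}
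Given a family $\mathcal X$ of vertex sets, we can find in time polynomial in
the input and $|\mathcal X|$ a feasible set whose length is at most
$\eps\ell(H)$ plus the price of any plan of width $p$ with all its sets in
$\mathcal X$.
\end{lemma}

\begin{proof}
Take $X\in\mathcal X$, a boundary, and admissible values inside $X$. Extend
these values by $H/q$ inside $V\sm X$. The \emph{profile} maps
$T\subseteq V\sm X$ to the largest violation of $S\cup T$ over $S\subseteq X$.
By Lemma~\ref{lem:summary}(ii), applied to $V\sm X$, it depends only on the
sketch of $T$; it vanishes when $T$ splits $kq$ or more elements of $H$ inside
$V\sm X$. It can be computed by minimum cuts, one for each demand and
orientation. It is determined by a summary, so we can list a polynomial set
of candidates containing all profiles.

For each $X$ and boundary, in order of $|X|$, we generate vectors inside $X$.
For each profile we keep one that minimizes $\sum_e\ell_e\min\{1,\rho y_e\}$.
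There are two ways to generate a vector.
\begin{itemize}
\item For each candidate profile, minimize $\ell(y)$ subject to $y_e=1$ for
the links of $H$ inside $X$ and to the profile being pointwise at most the
candidate. This is a linear program with a minimum-cut separation oracle.
Round its solution up to admissible values.
\item For each partition of $X$ into $X_1,X_2\in\mathcal X$ and each pair of
boundaries consistent with each other and with that of $X$, combine the
vectors kept for $X_1$ and $X_2$ with the values between them.
\end{itemize}

In the second case, the profile $\pi$ of $X$ and the profile $\pi_1$ of $X_1$
satisfy
\[
\pi(T)=\max_{S_2\subseteq X_2}\max\{0,\ \pi_1(S_2\cup T)-v(S_2\cup T)\},
\]
where $v\ge0$ is the value contributed, in excess of $H/q$, by the links
inside $V\sm X_1$. So $\pi$ is monotone in $\pi_1$, and likewise in the
profile of $X_2$.

Now fix a plan. By induction on its tree, each of its sets has a kept vector,
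for the boundary given by the plan, whose profile is at most that of the plan.
The objective of this vector is at most the price of the links inside the set,
plus $\eps\ell(H)/m$ per link. At the root the profile is zero, which means
feasibility. Apply Lemma~\ref{lem:round} to the best feasible vector kept for
$V$.
\end{proof}

\subsection{Revealing a constant fraction of a leaf}

Put $\gamma=1/(32\rho k^5)$. It is essential that $\gamma$ does not depend on
the width.

\begin{lemma}\label{lem:reveal}
Let $X$ be a leaf of a plan, splitting at most $p$ elements of positive value.
Suppose that $y$ is integral inside $X$. Let $F_X$ be the set of hidden links
of value one in $X$, and let $M=\ell(F_X)$. Then one of the following holds.
\begin{enumerate}[(i)]
\item The hidden links of $X$ can be given new values so that we still have a
plan, and their price is at most $M$ plus $\eps\ell(H)/m$ per link.
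\item The tree can be extended below $X$ so that links of $F_X$ of length at
least $\gamma M$ cease to be hidden. The new sets split at most $p'$ elements
of positive value, where $p'$ depends only on $p$, $g$ and $k$. They belong to
a family computable in polynomial time from $X$ and $p$, without knowing the
plan.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the boundary of $X$ in the plan, and take a summary of $V\sm X$.
We describe a computation that uses only these data. To obtain the family in
(ii), we run it for all possible boundaries and summaries, skipping those that
lead to an infeasible linear program.

A \emph{type} is a tuple $(T,v,\Pi',j)$. Here $T$ represents a sketch of the
summary, $v$ is the corresponding inner value, $\Pi'\subseteq\Pi$, and
$1\le j\le k$. The number of types is bounded in terms of $p$ and $k$. A set
$S\subseteq X$ \emph{fits} the type if $S\cup T$ splits every link of $\Pi'$
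and no element of $\Pi\sm\Pi'$.

Let $I$ be a set of elements inside $X$ that includes those of $H$. Write
$c_I(S)$ for the capacity of the elements of $I$ split by $S$, and define
\[
\sigma(S)=\Bigl\lceil j-v-\sum_{e\in\Pi'}c_ey_e\Bigr\rceil-c_I(S)\le k.
\]
Call $S$ \emph{deficient} for $I$ if, for some type, it fits,
$f(S\cup T)\ge j$, and $\sigma(S)\ge1$. By Lemma~\ref{lem:summary}(ii) and the
feasibility of the plan,
\begin{equation}\label{eq:cross}
\text{every deficient set splits a link of }F_X\sm I.
\end{equation}
Let $\mathrm{LP}(I)$ minimize $\ell(z)$ over vectors $z\ge0$ on the links
inside $X$ that are not in $I$, subject to $z(\delta(S))\ge1$ for all deficient
$S$. To separate, enumerate the type, the oriented demand, and the fewer than
$k$ elements of $I$ that may be split, and compute a minimum cut.

Let $I_1$ consist of the elements of $H$ inside $X$. For $i=1,\dots,k$, let
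$z^i$ solve $\mathrm{LP}(I_i)$, and put $I_{i+1}=I_i\cup\{e:z^i_e\ge1/k\}$.

\emph{Case 1: $\ell(z^i)\le M/(\rho k^2)$ for all $i$.} Give each hidden link
the value $\min\{1,k\sum_iz^i_e\}$, rounded up. The price is as claimed in
(i), and all of $I_{k+1}$ has value one. If some set were violated,
Lemma~\ref{lem:summary} would give a set $S$ of inner value less than $k$ that
is deficient for $I_{k+1}$, and hence for every $I_i$. Since
$z^i(\delta(S))\ge1$ and the inner value is less than $k$, the set $S$ splits a
link of $I_{i+1}\sm I_i$ for each $i$. These are $k$ links of value one, a
contradiction.

\emph{Case 2: $\Lambda=\ell(z^i)>M/(\rho k^2)$ for some $i$.} Put $I=I_i$.
Compute an optimal dual solution supported on at most $m$ sets~\cite{GLS}, and
round it down to multiples of $\Lambda/(2m)$. This gives a multiset of between
$m$ and $2m$ deficient sets, each of weight $\Lambda/(2m)$. The sets splitting
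a link $e\notin I$ inside $X$ have total weight at most $\ell_e$. Each set comes
with a type and with a demand of requirement at least $j$ separated by
$S\cup T$.

Colour each ring blue independently with probability $1/(2k)$. Keep a set if
both rings of its demand are blue and $S\cup T$ splits no blue ring. As
$S\cup T$ splits fewer than $k$ rings, this has probability at least
$1/(8k^2)$. By conditional expectations, we find a colouring that keeps at
least this fraction of the sets.

We now uncross sets of equal type. We maintain that each set $S$ fits its type
and has $\sigma(S)\ge1$, and that $S\cup T$ splits no blue ring and separates
a blue demand of requirement at least $j$. Let $S$ and $S'$ be incomparable
and of the same type. Since
\[
c_I(S\sm S')+c_I(S'\sm S)\le c_I(S)+c_I(S'),
\]
we may assume $\sigma(S\sm S')\ge1$. Among the elements of $\Pi$, the set
$S\sm S'$ can split only free elements of $\Pi'$. Therefore
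$\val_H(S\sm S')<j$, so $S\sm S'$ separates no demand of requirement at least
$j$. It also splits no blue ring.

Replace $S$ and $S'$ by $S\cap S'$ and $S\cup S'$. These fit the type, and
together with $T$ they split no blue ring. They differ from $S$ and $S'$,
respectively, by $S\sm S'$. So by~\eqref{eq:parity}, together with $T$ they
separate the blue demands of the sets they replace. Discard a new set if its
$\sigma$ is not positive.

By submodularity, the weight on a link does not increase and the sum of
$\sigma$ does not decrease. In particular, at least a $1/k$ fraction of the
sets survives. Each step discards a set or increases $\sum|S|^2$, so the
process ends after polynomially many steps. We are left with one chain of
deficient sets per type, of total weight at least
$\Lambda/(16k^3)>2\gamma M$.

The sets that split more than $1/\gamma$ links of $F_X\sm I$ have total weight
at most $\gamma M$. Call the other sets \emph{useful}. They have weight at
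least $\gamma M$, so by~\eqref{eq:cross} the links of $F_X$ that they split
have length at least $\gamma M$. Each useful set splits at most $k+1/\gamma$
elements of positive value inside $X$.

Split $X$ along the useful sets of the first chain, starting with the largest.
Split each resulting leaf in the same way along the second chain, and so on,
omitting empty sets. Every new set is the intersection of $X$ with at most two
sets per type, each of which is useful or the complement of a useful set. This
bounds $p'$. The family in (ii) consists of all such intersections formed from
arbitrary members of the chains, for all $i$ with $\ell(z^i)>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sweep}}

Split $V$ along the good members of $\mathcal C$, starting with the largest.
The links of $H$ inside the leaves are exactly those of $U$. Give value one to
$F\cup U$, value $1/q$ to the rest of $H$, and value zero to all other links.
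This is a plan of width $2t$. Declare all its leaves \emph{open}.

In one round, apply Lemma~\ref{lem:reveal} to each open leaf in turn. In case
(i), change the values and close the leaf. In case (ii), replace it by its new
leaves, which are open. Let $M^*$ be the length of the hidden links of $F$ in
open leaves. The price of the plan is always at most
\[
\ell(F)+\ell(U)+2\eps\ell(H)+(\rho-1)M^*.
\]
Here one term $\eps\ell(H)$ pays for $H/q$, and the other for the rounding in
case (i).

Each round multiplies $M^*$ by at most $1-\gamma$. After
$\lceil\gamma^{-1}\ln(\rho/\eps)\rceil$ rounds, the price is at most
$\ell(F)+\ell(U)+3\eps\ell(H)$, and the width is still bounded by a constant.

The algorithm starts from all differences of members of
$\mathcal C\cup\{\varnothing,V\}$. For the same number of rounds, it adds the
family of Lemma~\ref{lem:reveal}(ii) for every set found so far. The result
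$\mathcal X$ has polynomial size and contains all sets of the final plan,
whatever $F$ is. Lemma~\ref{lem:dp} returns a solution of length at most
$\ell(F)+\ell(U)+4\eps\ell(H)$. Rescaling $\eps$ completes the proof. \qed

\section{Conclusion and Outlook}

On a fixed surface, network design with bounded requirements has a
deterministic PTAS under both edge and vertex failures, and no edge needs to
be duplicated. In particular, for every fixed $k$ this covers $k$-edge- and
$k$-vertex-connected subgraphs on any terminal set, with arbitrary lengths.
The corresponding augmentation problems are obtained by giving the existing
edges length zero.

Our scheme is not efficient: the exponent of its running time depends on
$\eps$, $g$ and $k$. For the problems that~\cite{BDT} handles, including
subset TSP, which we do not treat, its $O(n\log n)$-time schemes remain the
ones to use. We do not know whether Theorem~\ref{thm:main} holds with an
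exponent independent of $\eps$. We also leave open the cases of vertex costs
and of graphs excluding a fixed minor. For the latter, the embedding enters
our argument only in Sections~\ref{sec:prelim} and~\ref{sec:structure}, and
the main missing piece is an analogue of Theorem~\ref{thm:structure}.

\end{document}
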